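\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cG}{\mathcal{G}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}\newcommand{\cT}{\mathcal{T}}
\newcommand{\ZZ}{\mathbb{Z}}\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}\newcommand{\NN}{\mathbb{N}}
\newcommand{\Aff}{\mathbb{A}}\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Gm}{\mathbb{G}_m}\newcommand{\Ga}{\mathbb{G}_a}
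\newcommand{\GL}{\mathrm{GL}}\newcommand{\St}{\mathrm{St}}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\coker}{coker}\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Local structure at non-reductive points]{The \'etale local structure of algebraic stacks at points with non-reductive stabilizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct \'etale charts $[\Spec A/P]$, with $P\subseteq\GL_n$ parabolic, for algebraic stacks with affine stabilizers over an arbitrary base. They exist at every point where some one-parameter subgroup contracts the stabilizer onto a geometrically reductive group and has no negative weight on the tangent space. The theorem of Alper, Hall and Rydh concerns the case of a trivial one-parameter subgroup and a linearly reductive group. We also show that no condition on a non-reductive stabilizer alone can suffice: in every characteristic, every such group is the stabilizer of a point that has no \'etale neighborhood which is a quotient stack. Applications are given to $\Theta$-strata and to the linearity of group schemes.
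\end{abstract}
\maketitle

\section{Introduction}

Alper, Hall and Rydh \cite{AHR20,AHR} proved that a stack with affine stabilizers is \'etale-locally a quotient stack at each point with linearly reductive stabilizer. They raised the possibility that this remains true when the stabilizer is not reductive \cite[\S1.2]{AHR20}. This paper treats that question. We extend their theorem to non-reductive stabilizers under a sign condition on weights (Theorem~\ref{T:main}). We then prove that the unconditional statement fails for \emph{every} stabilizer that is not geometrically reductive (Theorem~\ref{T:converse}).

\subsection{A local structure theorem}
If $\lambda$ is a cocharacter of a group acting on a module $M$, we write $M=\bigoplus_w M^w$ for the weight decomposition.

\begin{definition}\label{D:graded}
Let $\lambda$ be a diagonal cocharacter of $\GL_{n,\ZZ}$. Let $P$ be the parabolic subgroup of those $g$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists. A \emph{graded presentation} of a stack $\cW$ is an isomorphism $\cW\cong[\Spec A/P]$ such that $A$ has weights $\le0$. A stack with a graded presentation is \emph{graded fundamental}.
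\end{definition}

Such a stack is a quotient stack with the resolution property. For trivial $\lambda$ we obtain the \emph{fundamental} stacks $[\Spec A/\GL_n]$ of \cite{AHR}.

Let $x$ be a geometric point of a stack $\cX$ over $S$. Its stabilizer $G_x$ acts on the tangent space $T_x$ of first-order deformations of $x$ over $S$. For an affine algebraic group $H$ mapping to $G_x$ and a cocharacter $\lambda\colon\Gm\to H$, consider the following conditions.
\begin{enumerate}
\item[(G1)] The ring $\cO(H)$ has weights $\le 0$ under conjugation. Equivalently, conjugation by $\lambda$ extends to an action of the monoid $\Aff^1$.
\item[(G2)] The centralizer $Z_H(\lambda)$ is geometrically reductive, that is, its reduced identity component is reductive.
\item[(G3)] The tangent space $T_x$ has weights $\ge0$.
\end{enumerate}
For a suitable $\lambda$, the first two conditions hold for every parabolic subgroup of a reductive group. They also hold for the graded groups $U\rtimes\Gm$ of non-reductive invariant theory \cite{BDHK}. The group $H$ need not be smooth or connected.

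The main case of the following theorem is $\cW_0=\cG_x$.

\begin{theorem}[Local structure]\label{T:main}
Let $\cX$ be an algebraic stack with affine stabilizers, quasi-separated and locally of finite presentation over a quasi-separated algebraic space $S$. Let $x\in|\cX|$ be any point, with residual gerbe $\cG_x$ and image $s\in|S|$. Let $h_0\colon\cW_0\to\cG_x$ be a smooth morphism from a gerbe over a field. Assume that the geometric stabilizer $H$ of $\cW_0$ is affine and has a cocharacter $\lambda$ satisfying \textup{(G1)--(G3)}, and that either
\begin{enumerate}
\item[(a)] $h_0$ is \'etale; or
\item[(b)] $Z_H(\lambda)$ is linearly reductive and the relative tangent complex of $h_0$ has cohomology of weights $\le0$.
\end{enumerate}
Then there is a cartesian square
\[
\xymatrix{\cW_0\ar[r]^{h_0}\ar[d]&\cG_x\ar[d]\\ \cW\ar[r]^h&\cX}
\]
in which $\cW=[\Spec A/P]$ is graded fundamental and $h$ is \'etale in case \textup{(a)} and smooth in case \textup{(b)}. In addition, we can arrange that:
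\begin{enumerate}
\item the point of $\cW_0$ is closed in $\cW_s$ if $\kappa(x)/\kappa(s)$ is finite;
\item $h$ is representable if $h_0$ is representable and $\cX$ has separated diagonal; and
\item $\cW$ is fundamental if $\lambda$ is trivial.
\end{enumerate}
\end{theorem}

When $H\subseteq G_x$, the tangent complex in (b) is just the tangent space of $G_x/H$ at the base point.

\begin{remark}[Known results]
For trivial $\lambda$ and linearly reductive $H$, this is \cite[Thm.~1.1]{AHR} if $\kappa(x)/\kappa(s)$ is finite and \cite[Thm.~1.4]{AHHR} in general. In that case $h$ can also be made affine when $h_0$ is representable and the diagonal is affine. We do not claim this for non-trivial $\lambda$.

For trivial $\lambda$ and geometrically reductive $H$, case (a) is the statement asked for in \cite[Question~1.9]{AHR20} and conjectured in \cite[\S6]{AH}. Our main concern is non-trivial $\lambda$. Here the closest earlier work is \cite[Thm.~1.3]{AHL}, which uses the same sign conditions. It deduces coherent completeness of a stack already given as a quotient from the corresponding statement for the Levi factor. We also recall that Rydh has advocated positively graded stabilizers in lectures, but we know of no written local structure theorem for them.
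\end{remark}

The proof has the four steps of \cite{AHR}:
\begin{enumerate}
\item Deform $h_0$ over the infinitesimal neighborhoods of $x$, together with a graded presentation of $\cW_0$.
\item Show that the resulting adic sequence has a coherently complete limit.
\item Map this limit to $\cX$ by Tannaka duality.
\item Algebraize, following \cite{CJ} and \cite[\S2]{AHHR}.
\end{enumerate}
The first two steps are obstructed, because $\cW_0$ has higher cohomology. We deal with this by changing the presentation. We embed $P$ in a larger parabolic group, using a representation for which the obstruction groups vanish in all orders at once (Theorem~\ref{T:vanishing}).

This representation is a tensor product of two factors. The first is a truncation of the regular representation of the unipotent radical, as in Birkhoff's proof of Ado's theorem for nilpotent Lie algebras. The second, needed only in positive characteristic, is a Steinberg module of the Levi factor. The use of Steinberg modules is suggested in \cite{AH}, and our vanishing theorem for them follows the method of Srinivas and van der Kallen \cite{SK}.

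\subsection{Necessity of the hypotheses}
By a \emph{quotient stack} we mean a stack $[Y/\GL_n]$ with $Y$ an arbitrary algebraic space. A \emph{quotient chart} at $x\in|\cX|$ is an \'etale morphism from a quotient stack to $\cX$ whose image contains $x$. It need not be representable or preserve stabilizers.

\begin{theorem}[Unconditional charts]\label{T:converse}
Let $\cG$ be a gerbe with affine stabilizer over a field $k$. Let $D=k$ if $k$ has characteristic zero, and let $D$ be a Cohen ring of $k$ otherwise. The following are equivalent.
\begin{enumerate}
\item The stabilizer of $\cG$ is geometrically reductive.
\item Every quasi-separated stack of finite type over $k$ with affine stabilizers has a quotient chart at each closed point with residual gerbe $\cG$.
\item Every stack of finite type over $D$ with affine diagonal has a quotient chart at each closed point with residual gerbe $\cG$.
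\end{enumerate}
\end{theorem}

None of (G1), (G2), (G3) can be omitted from Theorem~\ref{T:main} (Remark~\ref{R:each}). Together they are also necessary for a chart of the stated form (Remark~\ref{R:necessary}).

We leave two questions open. We do not classify the pairs $(G_x,T_x)$ that guarantee a quotient chart of some other form. We also do not decide whether $D$ can be replaced by $k$ in (3) in positive characteristic.

\subsection{Applications}
Let $\cX$ and $S$ be as in Theorem~\ref{T:main}. Let $\Theta=[\Aff^1/\Gm]$, and let $\Filt(\cX)$ be the stack of maps $\Theta\to\cX$ \cite{HL}. A geometric point $x$ and a cocharacter $\lambda$ of $G_x$ define a \emph{split filtration} $\Theta\to B\Gm\to\cX$. The next result has no hypothesis on weights.

\begin{corollary}[Filtrations and $\Theta$-strata]\label{C:filt}
If $Z_{G_x}(\lambda)$ is geometrically reductive, then the split filtration defined by $(x,\lambda)$ has a graded fundamental \'etale neighborhood in $\Filt(\cX)$ with the same residual gerbe. The same holds in any $\Theta$-stratum of $\cX$ containing it.
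\end{corollary}

\begin{corollary}[Linearity of group schemes]\label{C:linear}
Let $G\to S$ be a smooth separated group algebraic space of finite presentation with connected affine fibers. Suppose that the geometric fiber at $s$ has a cocharacter satisfying \textup{(G1)} and \textup{(G2)}. Then there is a monomorphism $G\to\GL_n$ over an \'etale neighborhood of $s$.
\end{corollary}

This fails when the fiber is $\Ga$ (Example~\ref{E:cusp}).

\subsection{Overview}
Section~\ref{S:graded} contains the basic properties of graded fundamental stacks and Section~\ref{S:vanishing} the vanishing theorems. Step (2) is carried out in Section~\ref{S:complete}. Theorem~\ref{T:main} and its corollaries are proved in Section~\ref{S:local}, and Theorem~\ref{T:converse} in Section~\ref{S:counter}.

\subsection{Conventions and recollections}
We use the terminology of \cite{AHR}, with the numbering of the version of March 2025. In particular, a stack is \emph{linearly fundamental} if it is fundamental and cohomologically affine. A noetherian stack is \emph{coherently complete} along a closed substack if its coherent sheaves are equivalent to compatible systems of coherent sheaves on the infinitesimal neighborhoods. We use the following four results.

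\begin{enumerate}
\item[(R1)] \emph{Tannaka duality} (\cite{HR19}, \cite[\S1.7]{AHR}). Let $\cY$ be locally excellent and coherently complete along $\cY_0$, and let $\cX$ be noetherian with affine stabilizers. Then compatible morphisms from the infinitesimal neighborhoods $\cY_n$ to $\cX$ extend to $\cY$.
\item[(R2)] \emph{Formal functions} (\cite[Thm.~4.1, Rem.~4.4]{AHR}, \cite[Cor.~4.9]{AHL}). Let a reductive group scheme $L$ act on an algebra $B$ of finite type over a noetherian ring, and let $J$ be an invariant ideal. If $B^L$ is $J^L$-adically complete, then $F^L=\varprojlim_n(F/J^nF)^L$ for every finite equivariant $B$-module $F$.
\item[(R3)] \emph{Artin approximation} \cite[Thm.~3.8]{AHR}. Let $R$ be an excellent ring, $\fa$ an ideal and $c\ge0$. A point of a limit preserving functor over the $\fa$-adic completion agrees modulo $\fa^{c+1}$ with a point over an \'etale $R$-algebra $R'$ such that $R'/\fa R'=R/\fa$.
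\item[(R4)] \emph{Approximation of complexes} \cite[\S3]{CJ}. Let $J$ be an ideal in the Jacobson radical of a noetherian ring, and let $F_2\xrightarrow{\alpha}F_1\xrightarrow{\beta}F_0$ be an exact sequence of finite modules. If $c$ is large, then every complex $(\alpha',\beta')$ congruent to $(\alpha,\beta)$ modulo $J^{c+1}$ satisfies $\gr_J\coker\beta'\cong\gr_J\coker\beta$ as graded modules.
\end{enumerate}

\section{Parabolic groups and graded fundamental stacks}\label{S:graded}

Let $P$ be as in Definition~\ref{D:graded}. Write $P=U\rtimes L$, where $L$ is the centralizer of $\lambda$, a product of general linear groups. Under conjugation, $\cO(P)$ has weights $\le0$, and $\cO(U)=\cO(P/L)$ is a polynomial ring on variables of negative weight. It follows that for every $P$-module $M$, the sum $M^{\ge w}$ is a submodule and $U$ acts trivially on $M^{\geq w}/M^{>w}$.

Given a graded presentation $\cW=[\Spec A/P]$, we identify quasi-coherent sheaves with equivariant $A$-modules $M$. The weights of a sheaf are those of $M$, and its cohomology is $H^*(P,M)$.

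\begin{lemma}[Shrinking]\label{L:shrink}
Let $\cW=[\Spec A/P]$ be a graded presentation. Then $A^P=A^L$. Every open neighborhood of a closed substack $\cW_0$ contains a neighborhood of the form $[\Spec A_f/P]$ with $f\in A^P$, and this is again a graded presentation.
\end{lemma}
\begin{proof}
We have $A^L\subseteq A^0=A^{\ge0}$, and $U$ acts trivially on this submodule. Let $I$ and $I'$ be ideals defining $\cW_0$ and the complement of the neighborhood. The map $A\to A/I\times A/I'$ is surjective and $L$ is geometrically reductive. Hence a power of the idempotent $(1,0)$ lifts to some $f\in A^L$.
\end{proof}

\begin{lemma}[Induction]\label{L:induction}
Over a field, let $H\subseteq P$ be a closed subgroup through which $\lambda$ factors, with $H\cap L$ geometrically reductive. Then $P/H$ is affine, and $\Ind_H^P$ takes modules of weights $\le0$ to modules of weights $\le0$. Moreover $\cO(P/H)^0=\cO(L/(H\cap L))$.
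\end{lemma}
\begin{proof}
Since $H$ is closed, it is stable under the action of $\Aff^1$ extending conjugation by $\lambda$. Thus $H=(H\cap U)\rtimes(H\cap L)$, and there is a fibration $P/H\to L/(H\cap L)$ with fiber $U/(H\cap U)$. The base is affine by Matsushima's theorem \cite[Thm.~9.4.1]{Alp}. The fiber is a homogeneous space of a unipotent group, so it is affine too. Hence $P/H$ is affine.

An element of $\Ind_H^PM$ is a function $f\colon P\to M$ with $f(gh)=h^{-1}f(g)$. We have
\[
(\lambda(t)f)(g)=f(\lambda(t)^{-1}g)=\lambda(t)\,f(\lambda(t)^{-1}g\lambda(t)).
\]
So the weights of $\Ind_H^PM$ occur in $\cO(P)\otimes M$, with the conjugation action on $\cO(P)$. Finally, a function of weight zero is invariant under $\Aff^1$. It therefore factors through the retraction $P/H\to L/(H\cap L)$.
\end{proof}

\begin{proposition}[Presentations of gerbes]\label{P:gerbe}
Let $\cG$ be a gerbe over a field $F$ with affine geometric stabilizer $H$, and let $N$ be a vector bundle on $\cG$. Suppose that $H$ has a cocharacter which satisfies \textup{(G1)} and \textup{(G2)} and has weights $\le0$ on the fiber of $N$. Then $\cG$ has a graded presentation $[\Spec A/P]$ in which $N$ has weights $\le0$.

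If the centralizer of the cocharacter is linearly reductive, we can take $[\Spec A^0/L]$ to be linearly fundamental. If the cocharacter is trivial, we can take the one defining $P$ to be trivial.
\end{proposition}
\begin{proof}
We regard $H$ as a group over $\overline F$. Let $\Sigma$ be the set of conjugacy classes of cocharacters with the stated properties, including linear reductivity if it is assumed. The group $\Aut(\overline F/F)$ acts on $\Sigma$ with finite orbits. We first find a fixed class.

Let $\overline H$ be the quotient of $H_\red$ by its unipotent radical, and fix a maximal torus $T\subseteq H$. If $\lambda$ satisfies (G1), then $H$ is the semidirect product of a connected unipotent group and $Z_H(\lambda)$. So the image of $\lambda$ in $\overline H$ is central. As $T\to\overline H$ is injective, each class in $\Sigma$ has a unique representative in $T$. Thus $\Sigma$ embeds in the group of central cocharacters of $\overline H$, on which $\Aut(\overline F/F)$ acts additively.

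The set $\Sigma$ is closed under addition. Indeed, let $\lambda,\lambda'$ be representatives in $T$. The conditions on weights clearly pass to $\lambda+\lambda'$. Since both cocharacters have weights $\le0$ on $\cO(H)$, we have $Z_H(\lambda+\lambda')=Z_H(\lambda)\cap Z_H(\lambda')$. The limit of conjugation by $\lambda'$ exhibits this group as a quotient of $Z_H(\lambda)$, so it is geometrically (resp.\ linearly) reductive. Summing over an orbit, we obtain a fixed class $\lambda\in\Sigma$.

Choose a finite extension $F'/F$ over which a point of $\cG$, the cocharacter $\lambda$ and a faithful representation $E$ of $H$ are defined. By (G1), the $E^{\ge w}$ are subbundles of $E$ on $\cG_{F'}$. Let $\pi\colon\cG_{F'}\to\cG$ be the projection, and filter $\pi_*E$ by the subbundles $\pi_*E^{\ge w}$.

Over $\overline F$, the bundle $\pi_*E$ surjects onto $E$, so it is faithful. Its $w$th graded piece is an iterated extension of Galois conjugates of $E^{\ge w}/E^{>w}$. Since the class of $\lambda$ is fixed, this piece is pure of weight $w$. The filtered bundle therefore defines a morphism $\cG\to BP$, which over $\overline F$ is induced by an embedding $H\subseteq P$ compatible with the cocharacters. All the assertions can be checked over $\overline F$, where they follow from Lemma~\ref{L:induction}.
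\end{proof}

\begin{proposition}[Representability]\label{P:rep}
Let $h\colon\cW\to\cX$ be a morphism of finite type of noetherian stacks, where $\cW=[\Spec A/P]$ is graded fundamental and $\cX$ has separated diagonal. If $h$ is representable on a closed substack $\cW_0$, then it is representable on a neighborhood of $\cW_0$.
\end{proposition}
\begin{proof}
The relative inertia $I_h$ is a closed subgroup of the inertia of $\cW$, and it is trivial over $\cW_0$. By Lemma~\ref{L:shrink}, we may assume that it is unramified over $\cW$. Its identity section is then open and closed. The proposition is known for fundamental stacks \cite[Prop.~5.3(2)]{AHR}. Since $A^L=A^P$, we may thus also assume that $[\Spec A/L]\to\cX$ is representable.

Let $y$ be a geometric point of $\Spec A$, and let $g\in P$ be an element of its stabilizer that lies in $I_h$. The curve $t\mapsto(\lambda(t)y,\lambda(t)g\lambda(t)^{-1})$ extends to $\Aff^1$. It lies in $I_h$ because $I_h$ is closed. Its value $(y_0,g_0)$ at $0$ has $g_0\in L$, so $g_0=1$. As $\Aff^1$ is connected, $g=1$. Hence $I_h$ is trivial.
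\end{proof}

\section{Vanishing theorems}\label{S:vanishing}

\subsection{Steinberg modules}
In this subsection, $G$ is a product of special linear groups over $\FF_p$. Let $\nabla(\mu)$ be the induced module with dominant highest weight $\mu$. Let $\St_r=\nabla((p^r-1)\rho)$ be the $r$th Steinberg module, which is self-dual. We write $M^{(s)}$ for $M$ with $G$ acting through the $s$th power of Frobenius.

Call a $G$-module $M$ \emph{good} if $H^i(G,M\otimes\nabla(\mu))=0$ for all $i>0$ and all $\mu$. Good modules are acyclic. They are stable under direct sums, direct summands, extensions, filtered unions and cokernels of injections. We use three standard facts.
\begin{enumerate}
\item[(i)] A finite-dimensional module is good if and only if it is filtered by modules $\nabla(\mu)$. The tensor product of such a module with any good module is good \cite[II.4.16, II.4.21]{Jan}.
\item[(ii)] If $W$ is finite-dimensional, then $\St_r\otimes W$ is good for $r\gg0$. Indeed, it is induced from a module of the Borel subgroup with only dominant weights, and Kempf's vanishing theorem applies.
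\item[(iii)] If $N$ is finite-dimensional and good, and $r\ge s$, then $\St_r\otimes N^{(s)}$ is good. This follows from (i) and the formula $\St_s\otimes\nabla(\mu)^{(s)}\cong\nabla((p^s-1)\rho+p^s\mu)$ \cite[II.3.19]{Jan}.
\end{enumerate}

\begin{proposition}\label{P:steinberg}
Let $G$ act on a finitely generated $\FF_p$-algebra $A$, and let $M$ be a finite equivariant $A$-module. Then $\St_r\otimes M$ is good for all $r\gg0$. In particular, $\End(\St_r)\otimes M$ is acyclic for all $r\gg0$.
\end{proposition}
\begin{proof}
\textbf{Step 1: Cones over Grassmannians.}
Let $Z_1,\dots,Z_l$ be Grassmannians of standard representations of factors of $G$, and put $C_j=\bigoplus_{d\ge0}H^0(Z_j,\cO(d))$. We allow $Z_j$ to be a point, in which case $C_j=\FF_p[z]$. We first treat the algebra $A=(C_1\otimes\dots\otimes C_l)^{(s)}$, by induction on $l$. The case $l=0$ is (ii).

The algebra $A$ is $\NN^l$-graded. Order $\NN^l$ by total degree and then lexicographically. Choose a finite-dimensional $G$-submodule $W$ generating $M$, and filter $M$ by the $G$-submodules $\sum_{e\le d}A_eW$. It suffices to treat the associated graded module, so we may assume that $M=\bigoplus_d M_d$ is $\NN^l$-graded.

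Let $\mathcal M$ be the corresponding coherent sheaf on $Z=\prod Z_j$, where $G$ acts on $Z$ through the $s$th power of Frobenius. Then $M_d=H^0(Z,\mathcal M(d))$ when all $d_j$ are large. For fixed $j$ and $e$, the sum $\bigoplus_{d_j=e}M_d$ is a finite module over the product of the other $l-1$ factors, and induction applies to it. It is therefore enough to show that $\St_r\otimes H^0(Z,\mathcal M(d))$ is good whenever $r$ and all $d_j$ exceed a fixed bound.

Let $\mathcal S_j$ and $\mathcal Q_j$ be the tautological subbundle and quotient bundle on $Z_j$. The diagonal of $Z\times Z$ has the finite equivariant Koszul resolution
\[
\mathcal K_\bullet=\textstyle\bigwedge^\bullet\bigl(\bigoplus_j\mathcal S_j\boxtimes\mathcal Q_j^\vee\bigr).
\]
By the Cauchy formula \cite[Thm.~III.2.4]{ABW}, each term has a finite equivariant filtration with quotients $\mathcal A\boxtimes\mathcal B$. Here $\mathcal A$ is a vector bundle, and $\mathcal B$ is a tensor product over $j$ of Schur functors of the $\mathcal Q_j^\vee$. Such a Schur functor is the direct image of a line bundle on the flag variety. So if all $e_j$ are large, Kempf's theorem shows that $\mathcal B(e)$ has no higher cohomology and that $H^0(Z,\mathcal B(e))=N^{(s)}$, where $N$ is a tensor product of modules $\nabla(\mu)$.

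Fix $c\in\NN^l$ such that none of the finitely many sheaves $\mathcal M\otimes\mathcal A(c)$ has higher cohomology, and put $W_{\mathcal A}=H^0(Z,\mathcal M\otimes\mathcal A(c))$. The augmented Koszul complex is bounded, exact and flat over the first factor. It thus stays exact after tensoring with $\mathcal M(c)\boxtimes\cO(d-c)$. When all $d_j$ are large, taking sections gives a finite left resolution of $H^0(Z,\mathcal M(d))$. Its terms are filtered by modules $W_{\mathcal A}\otimes N^{(s)}$ with $N$ good.

Take $r\ge s$ so large that all $\St_r\otimes W_{\mathcal A}$ are good. This bound is independent of $d$. By self-duality, $\St_r$ is a direct summand of $\St_r^{\otimes3}$. Hence $\St_r\otimes W_{\mathcal A}\otimes N^{(s)}$ is a summand of
\[
\St_r\otimes(\St_r\otimes W_{\mathcal A})\otimes(\St_r\otimes N^{(s)}),
\]
which is good by (i) and (iii). A module with a finite left resolution by good modules is good, and Step 1 is complete.

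\textbf{Step 2: The general case.}
Replacing $A$ with the square-zero extension $A\oplus M$, we may assume that $M=A$. Let $C=\bigoplus_\mu\nabla(\mu)$. Let $D=\bigoplus_\mu D_\mu$ be the algebra of highest weight vectors of $A$, with the trivial action of $G$.

We use the following results of Grosshans and Mathieu; see \cite{Gro}, \cite[\S5]{FK} and \cite[\S1]{TK}. The algebra $D$ is finitely generated. The algebra $A$ has an exhaustive increasing filtration by $G$-submodules, indexed by $\NN$, such that $\gr A$ is a subalgebra of the finitely generated algebra
\[
A'=\textstyle\bigoplus_\mu D_\mu\otimes\nabla(\mu)\subseteq D\otimes C.
\]
Finally, there is an $s$ such that $a^{p^s}\in\gr A$ for all $a\in A'$.

Frobenius thus makes $\gr A$ a finite equivariant module over $A'^{(s)}$. Since $A'$ is a direct summand of $D\otimes C$ as an equivariant $A'$-module, $\gr A$ is a direct summand of the $G$-module
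\[
\gr A\otimes_{A'^{(s)}}(D\otimes C)^{(s)}.
\]
The algebra $C$ is generated by the fundamental representations \cite[II.14.20]{Jan}, so $D\otimes C$ is a quotient of some $C_1\otimes\dots\otimes C_l$. By Step 1, $\St_r\otimes\gr A$ is good for $r\gg0$. The same then holds for $\St_r\otimes A$.
\end{proof}

\subsection{Parabolic groups}

\begin{setup}\label{Setup}
Until the end of \S\ref{SS:closed}, the pair $(\Lambda,k)$ is either $(\QQ,\QQ)$ or $(\ZZ_{(p)},\FF_p)$. We regard $P$ as a group over $\Lambda$. A \emph{lattice} is a $P$-module that is finite and free over $\Lambda$. Every $P$-module that is finite over $\Lambda$ is a quotient of a lattice \cite[Prop.~3]{Ser}.
\end{setup}

For a lattice $E$ and an integer $a$, put
\[
E\langle a\rangle=\bigl(E\otimes\cO(P/L)\bigr)^{\ge a}.
\]
This is a lattice. If $E$ has weights $\ge a$, then the constant functions give an inclusion $E\subseteq E\langle a\rangle$, which splits over $\Lambda$.

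\begin{lemma}[Truncation]\label{L:trunc}
Let $N$ be a $P_k$-module.
\begin{enumerate}
\item If $N$ has weights $<0$, then $H^*(P,N)=0$.
\item If $N$ has weights $\le-a$, then $H^*(P,E\langle a\rangle\otimes N)=H^*(L,E\otimes N)$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (1), the Hochschild complex shows that $H^*(U,N)$ has weights $<0$. Since $\lambda$ is central in $L$, such a module has no $L$-cohomology. Now apply the Hochschild--Serre spectral sequence.

In (2), the quotient of $E\otimes\cO(P/L)\otimes N$ by $E\langle a\rangle\otimes N$ has weights $<0$. By (1), the two modules have the same cohomology. The first is $\Ind_L^P(E\otimes N)$, and $P/L$ is affine, so Shapiro's lemma applies.
\end{proof}

For a representation $V$ of $P_k$, choose a basis of weight vectors and let $P_V$ be the parabolic group defined by the resulting diagonal cocharacter. Then $P_k$ maps to $P_{V,k}$, whose Lie algebra is $\mathfrak p_V=\End(V)^{\ge0}$.

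\begin{theorem}[Vanishing]\label{T:vanishing}
Let $[\Spec A/P]$ be a graded presentation of a stack of finite type over $k$, and let $M$ be a finite equivariant $A$-module.
\begin{enumerate}
\item Every lattice $E$ is a quotient of a lattice $E'$ with $H^i(P,E'^\vee\otimes M)=0$ for all $i>0$.
\item If $M$ has weights $\le0$, then $P_k$ has a faithful representation $V$ with $H^i(P,\mathfrak p_V\otimes M)=0$ for all $i>0$.
\item If $M$ has weights $\le0$ and $[\Spec A^0/L]$ is linearly fundamental, then $H^i(P,M)=0$ for all $i>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
If $k=\FF_p$, let $G$ be the derived group of $L_k$. Extend $(p^r-1)\rho$ to a weight of $L$, and let $\St_r$ now denote the corresponding induced $L$-module over $\Lambda$. If $k=\QQ$, let $\St_r$ be the trivial module. We view $\St_r$ as a lattice through $P\to L$. Since $\lambda$ is central in $L$, the lattice $\End(\St_r)$ has weight zero. For every finite $L$-equivariant $A$-module $M'$, we have
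\begin{equation}\label{E:st}
H^i(L,\End(\St_r)\otimes M')=0\qquad\text{for all $i>0$ and $r\gg0$.}
\end{equation}
This is clear over $\QQ$. Over $\FF_p$ it follows from Proposition~\ref{P:steinberg}, as $L_k/G$ is a torus.

For (1), note that the weights of $M$ are bounded above. Choose $a$ such that $M$ has weights $\le-a$ and $E^\vee$ has weights $\ge a$. Let $E'$ be the dual of $E^\vee\langle a\rangle\otimes\End(\St_r)$. It surjects onto $E$. By Lemma~\ref{L:trunc},
\[
H^i(P,E'^\vee\otimes M)=H^i(L,\End(\St_r)\otimes E^\vee\otimes M),
\]
and \eqref{E:st} applies.

For (2), let $E$ be the sum of the standard and the trivial representation. Choose $a$ such that $E$ has weights $\ge a$, and put $V=E\langle a\rangle\otimes\St_r\otimes k$. An element of $P$ that acts trivially on $V$ does so on $\St_r$ and on $E\otimes\St_r$, hence on $E$. So $V$ is faithful. The module $E\langle a\rangle^\vee\otimes\End(\St_r)\otimes M$ has weights $\le-a$, so Lemma~\ref{L:trunc}(2) gives
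\[
H^i(P,\End(V)\otimes M)=H^i\bigl(L,\End(\St_r)\otimes E\otimes E\langle a\rangle^\vee\otimes M\bigr).
\]
This vanishes for $i>0$ and $r\gg0$ by \eqref{E:st}. Finally, $(\End(V)/\mathfrak p_V)\otimes M$ has weights $<0$. By Lemma~\ref{L:trunc}(1), we may replace $\End(V)$ with $\mathfrak p_V$.

For (3), Lemma~\ref{L:trunc}(2) with $E=\Lambda$ and $a=0$ gives $H^i(P,M)=H^i(L,M)=H^i(L,M^0)$. The last group is the cohomology of a quasi-coherent sheaf on $[\Spec A^0/L]$.
\end{proof}

\section{Coherent completeness and effectivity}\label{S:complete}

Let $P$ act on a finitely generated $\Lambda$-algebra $B$ with weights $\le0$. Let $J$ be an invariant ideal such that $B/J$ is a $k$-algebra. The ring $R=B^P=B^L$ is finitely generated over $\Lambda$ \cite[Thm.~6.3.3]{Alp}. Let $\widehat R$ be its completion along $\fa=J\cap R$, which is excellent \cite{KS}. Put
\[
\widehat B=B\otimes_R\widehat R,\qquad\widehat\cH=[\Spec\widehat B/P].
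\]
Note that $\widehat B/J^n\widehat B=B/J^n$ for all $n$.

\begin{theorem}[Coherent completeness]\label{T:complete}
The stack $\widehat\cH$ is coherently complete along $[\Spec(B/J)/P]$.
\end{theorem}
\begin{proof}
For full faithfulness, it suffices to show that $F^P=\varprojlim(F/J^nF)^P$ for every finite equivariant $\widehat B$-module $F$; see the proof of \cite[Lem.~4.6]{AHR}. Choose $b\geq 0$ such that $F$ has weights $\le b$, and put $Q=\cO(P/L)^{\ge-b}$. Sending $v\in F^L$ to the function $gL\mapsto gv-v$ gives an exact sequence
\[
0\to F^P\to F^L\to(F\otimes\cO(P/L))^L=(F\otimes Q)^L.
\]
The same sequence, with the same $Q$, exists for each $F/J^nF$. By flatness, $\widehat B^L=\widehat R$ and $(J\widehat B)^L=\fa\widehat R$. So the claim follows from (R2), applied to $F$ and $F\otimes Q$.

For essential surjectivity, let $(M_n)$ be a compatible system of coherent sheaves. The module $M=\bigoplus_n\ker(M_n\to M_{n-1})$ is finite over the $k$-algebra $\gr_JB$, which has weights $\leq 0$. Choose a lattice $E$ and a map $E\to M_0$ whose image generates. By Theorem~\ref{T:vanishing}(1), we may assume that $H^1(P,E^\vee\otimes M)=0$. The map then lifts successively to all $M_n$. By Nakayama's lemma, $(M_n)$ is a quotient of the system defined by $E\otimes\widehat B$.

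Apply the same argument to the kernel, taken in the abelian category of compatible systems. This exhibits $(M_n)$ as the cokernel of a map between systems that come from $\widehat\cH$. By full faithfulness, the map and its cokernel come from $\widehat\cH$ as well.
\end{proof}

\begin{theorem}[Effectivity]\label{T:effective}
Let $\{\cW_n\}$ be an adic sequence with compatible morphisms $\cW_n\to BP$. Assume that $\cW_0$ is of finite type over $k$, that $\cW_0\to BP$ defines a graded presentation, and that the ideal of $\cW_0$ in $\cW_1$ has weights $\le0$. Then there are $B$ and $J$ as above, with $\cW_0=[\Spec(B/J)/P]$, and a closed substack $\widehat\cW\subseteq\widehat\cH$ in which $\cW_0$ has infinitesimal neighborhoods $\cW_n$. In particular, $\widehat\cW$ is coherently complete along $\cW_0$.
\end{theorem}
\begin{proof}
A thickening of an affine scheme is affine, so $\cW_n=[\Spec A_n/P]$. The algebra $M=\bigoplus_n\ker(A_n\to A_{n-1})$ is generated over $A_0$ in degree one. It is thus finitely generated over $k$ and has weights $\le0$. Hence every $A_n$ has weights $\le0$.

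Choose a lattice $E$ and a map $E\to A_1$ whose image generates $A_1$ as a $\Lambda$-algebra. By Theorem~\ref{T:vanishing}(1), we may assume that $H^1(P,E^\vee\otimes M)=0$. The map then lifts compatibly to all $A_n$, and the lifts kill $E^{>0}$.

Put $B=\Sym(E/E^{>0})$ and $J=\ker(B\to A_0)$. The maps $B\to A_n$ are surjective because $B\to A_1$ is \cite[Lem.~4.14]{AHR}. So $JA_n=\ker(A_n\to A_0)$, and $(A_n)$ is a compatible system of quotients of the rings $B/J^{n+1}$. By Theorem~\ref{T:complete}, it comes from a quotient of $\widehat B$. A closed substack of a coherently complete stack is coherently complete.
\end{proof}

\section{The local structure theorem}\label{S:local}

\subsection{Neighborhoods of closed substacks}\label{SS:closed}
We keep Setup~\ref{Setup}.

\begin{theorem}\label{T:closed}
Let $\cX$ be a quasi-separated stack of finite type over $\Lambda$ with affine stabilizers. Let $\cX_0$ be a closed substack of $\cX_k$, with ideal $\cI\subseteq\cO_\cX$. Let $h_0\colon\cW_0\to\cX_0$ be smooth, and let $\cW_0=[\Spec A/P]$ be a graded presentation in which $h_0^*(\cI/\cI^2)$ has weights $\le0$. Assume that either
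\begin{enumerate}
\item[(a)] $h_0$ is \'etale; or
\item[(b)] $[\Spec A^0/L]$ is linearly fundamental, and the cohomology sheaves $\cT^{-1}$ and $\cT^0$ of the relative tangent complex of $h_0$ are locally free of weights $\le0$.
\end{enumerate}
Then $h_0$ is the restriction to $\cX_0$ of an \'etale (resp.\ smooth) morphism $h\colon\cW\to\cX$ with $\cW$ graded fundamental.
\end{theorem}
\begin{proof}
\textbf{Step 1: Deformation.}
Let $\cX_n$ be defined by $\cI^{n+1}$, and put $M=\bigoplus_nh_0^*(\cI^n/\cI^{n+1})$. This is a finitely generated $k$-algebra with weights $\le0$. Apply Theorem~\ref{T:vanishing}(2) to $M$ as a module over itself, and let $V$ be the resulting representation. By Lemma~\ref{L:induction}, the composition $\cW_0\to BP_k\to BP_V$ defines a new graded presentation, in which $M$ still has weights $\le0$. We claim that $h_0$ has compatible flat deformations $h_n\colon\cW_n\to\cX_n$, and that the new presentation extends to compatible morphisms $\cW_n\to BP_V$.

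In case (a), the $h_n$ exist by topological invariance of the \'etale site. This also covers non-representable $h_0$: a stack \'etale over a scheme is the same as a stack on its small \'etale site, and the general case follows by smooth descent. The obstructions to extending the $P_V$-torsor lie in the graded pieces of $H^2(\cW_0,\mathfrak p_V\otimes M)$, which is zero.

In case (b), the morphism $\cW_0\to\cX_0\times BP_V$ is smooth and representable. Its relative tangent bundle $\cT$ is an extension of the tangent complex of $h_0$ by the bundle associated with $\mathfrak p_V$. By Theorem~\ref{T:vanishing}(3), the sheaves $\cT^{-1}\otimes M$ and $\cT^0\otimes M$ have no higher cohomology. Neither has $\mathfrak p_V\otimes M$, so $H^2(\cW_0,\cT\otimes M)=0$. By \cite[Thm.~1.4]{Ols}, there are compatible flat deformations $\cW_n\to\cX_n\times BP_V$. This proves the claim.

\textbf{Step 2: Effectivity.}
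From now on we write $P$ for $P_V$. The sequence $\{\cW_n\}$ is adic, with associated graded algebra $M$. Theorem~\ref{T:effective} gives $B$, $J$ and $\widehat\cW\subseteq\widehat\cH$. By (R1), the $h_n$ extend to a morphism $\widehat h\colon\widehat\cW\to\cX$.

\textbf{Step 3: Algebraization.}
Choose lattices $E_1,E_2$ and an equivariant exact sequence
\[
E_2\otimes\widehat B\xrightarrow{\alpha}E_1\otimes\widehat B\xrightarrow{\beta}\widehat B
\]
such that $\widehat\cW=[\Spec(\coker\beta)/P]$. The sequence remains exact over the $J$-adic completion of $B$. Let $c\ge1$ be as in (R4) for the completed sequence.

To an $R$-algebra $R'$, assign the set of isomorphism classes of triples $(\alpha',\beta',h)$. Here $(\alpha',\beta')$ is an equivariant complex of the same shape over $B\otimes_RR'$, and $h$ is a morphism $[\Spec(\coker\beta')/P]\to\cX$. This functor is limit preserving. By (R3), there are an \'etale $R$-algebra $R'$ with $R'/\fa R'=R/\fa$ and a triple over $R'$ that agrees with $(\alpha,\beta,\widehat h)$ modulo $\fa^{c+1}$.

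Put $A'=\coker\beta'$ and $\cW=[\Spec A'/P]$. This is a graded presentation. Since $\fa\subseteq J$, the ideal $J^{c+1}A'$ defines $\cW_c$, and $h$ restricts to $h_c$. The rings $B\otimes_RR'$ and $\widehat B$ have the same $J$-adic completion. So (R4) gives an isomorphism $\gr_JA'\cong M$ of graded $B/J$-modules.

As $c\ge1$, we have $\cI A'+J^2A'=JA'$. The natural map $M\to\gr_JA'$ is therefore surjective. In each degree it is a surjection between isomorphic finite modules, so it is bijective. By Nakayama's lemma and Lemma~\ref{L:shrink}, we may shrink $\cW$ so that $\cI A'=JA'$, that is, $h^{-1}(\cX_0)=\cW_0$. The local criterion for flatness now shows that $h$ is flat along $\cW_0$. It is thus \'etale (resp.\ smooth) along $\cW_0$, and we conclude by shrinking once more.
\end{proof}

\subsection{Neighborhoods of points}

\begin{proof}[Proof of Theorem~\ref{T:main}]
\textbf{Step 1: Reduction to finite type.}
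We argue as in the proof of \cite[Thm.~5.6]{AHR}. Replace $S$ with an affine \'etale neighborhood whose fiber over $s$ is $\Spec\kappa(s)$, and $\cX$ with a quasi-compact neighborhood of $x$. Write $S=\varprojlim S_\alpha$ with $S_\alpha$ affine of finite type over $\ZZ$.

For large $\alpha$, the stack $\cX$ descends to a stack $\cX_\alpha$ of finite presentation over $S_\alpha$. We may assume that $\cX_\alpha$ has affine stabilizers \cite[Thm.~2.8]{HR15}, and separated diagonal if $\cX$ does. The gerbe $\cG_x$ is the limit of the residual gerbes of the images $x_\alpha$ of $x$, and is obtained from each of them by extension of the residue field. Hence $h_0$ descends as well. The hypotheses involve only stabilizers and relative tangent spaces, and are insensitive to extension of algebraically closed fields.

We may thus assume that $S$ and $\cX$ are of finite type over $\ZZ$. Let $k$ be the prime field of $\kappa(x)$, and let $\Lambda$ be as in Setup~\ref{Setup}. A solution over $\Lambda$ spreads out to some $\ZZ[1/N]$, so we may base change to $\Lambda$.

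\textbf{Step 2: The conormal sheaf.}
Let $\cI$ be the ideal of the reduced closure of $x$, and let $N$ be the restriction of $\cI/\cI^2$ to $\cG_x$. The cotangent complexes of $\cG_x\to\cX\to S$ give an exact sequence
\[
H^{-1}(\mathbb L_{\cG_x/S})\to N\to H^0(\mathbb L_{\cX/S}|_{\cG_x}).
\]
The geometric fiber of the last term is $T_x^\vee$. Since $\cG_x$ is smooth over $\kappa(x)$, the first term is a quotient of the pullback of $H^{-1}(\mathbb L_{\kappa(x)/S})$, and $G_x$ acts trivially on it. By (G3), $\lambda$ has weights $\le0$ on the fiber of $N$.

Apply Proposition~\ref{P:gerbe} to $\cW_0$ and $h_0^*N$. In case (b), use $h_0^*N\oplus\cT^{-1}\oplus\cT^0$ instead. We obtain a graded presentation $\cW_0=[\Spec A/P]$ in which this bundle has weights $\le0$. In case (b), the stack $[\Spec A^0/L]$ is linearly fundamental.

\textbf{Step 3: Spreading out.}
The reduced closure of $x$ has a dense open substack $\cX_0$ that is a gerbe over an integral affine $k$-scheme, with generic fiber $\cG_x$. After shrinking this scheme, $h_0$ extends to a smooth (resp.\ \'etale) morphism $\cW_0'\to\cX_0$, which is representable if $h_0$ is. We may assume that $\cW'_0$ is a gerbe over an affine scheme and is affine over $BP$. We may also assume that $\cT^{-1}$ and $\cT^0$ are locally free.

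The conditions on weights say that finitely many homogeneous generators vanish, so they hold after further shrinking. Linear fundamentality spreads out by \cite[Thm.~7.3]{AHR}, since we are over the field $k$.

Now apply Theorem~\ref{T:closed} to $\cW_0'\to\cX_0$, in an open substack of $\cX$ in which $\cX_0$ is closed. This gives $h\colon\cW\to\cX$, and its restriction to $\cG_x$ is $h_0$.

It remains to check the three additional claims. The closed substack $\cW_0'$ stays a gerbe over a scheme after base change to the original $S$. The residue field of $\cW_0$ is finite over $\kappa(x)$. If it is finite over $\kappa(s)$, it defines a closed point in the fiber of that scheme, which gives (1). Claim (2) follows from Proposition~\ref{P:rep} and Lemma~\ref{L:shrink}. If $\lambda$ is trivial, then so are all the cocharacters in the construction, which gives (3).
\end{proof}

\begin{remark}[Converse]\label{R:necessary}
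Suppose that $(\cW,w)\to(\cX,x)$ is \'etale and an isomorphism on residual gerbes, where $\cW=[\Spec A/P]$ is graded fundamental and $w$ is closed in its fiber. Then $H=G_x$ has a cocharacter satisfying (G1)--(G3).

Indeed, in a geometric fiber, $w$ gives a closed $P$-orbit, and this contains a closed $L$-orbit $Ly$. The latter contains $\lim_{t\to0}\lambda(t)y$, and $\lambda$ is central in $L$, so $\lambda$ fixes $y$. The stabilizer $P_y\cong G_x$ inherits (G1) from $P$. The centralizer $L_y$ is geometrically reductive by Matsushima's theorem. Finally, $T_x$ is a quotient of the tangent space of $\Spec A$ at $y$, which has weights $\geq 0$.
\end{remark}

\subsection{Proofs of the applications}

\begin{proof}[Proof of Corollary~\ref{C:filt}]
The stack $\Filt(\cX)$ is algebraic, quasi-separated and locally of finite presentation over $S$, with affine stabilizers \cite[Prop.~1.1.2]{HL}. Automorphisms of the split filtration are $\Gm$-equivariant maps $\Aff^1\to G_x$. Since $\Theta$ has no higher coherent cohomology, its first-order deformations are $\Gm$-equivariant maps $\Aff^1\to T_x$.

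Evaluation at $1$ thus identifies its stabilizer with the subgroup of $G_x$ on which the limit of conjugation by $\lambda$ exists, and its tangent space with $T_x^{\ge0}$. So (G1)--(G3) hold and Theorem~\ref{T:main}(a) applies. A $\Theta$-stratum is by definition open and closed in $\Filt(\cX)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:linear}]
The stack $BG$ has separated diagonal, and its tangent spaces over $S$ are zero. Theorem~\ref{T:main} gives a representable \'etale morphism $[\Spec A/P]\to BG$ whose image meets the fiber over $s$. The tautological section of $BG$ lifts over an \'etale neighborhood of $s$. The automorphism group of the lift has a monomorphism to $P$. It is also an open subgroup of $G$, so it equals $G$ because the fibers are connected.
\end{proof}

\section{Counterexamples}\label{S:counter}

We first give counterexamples with stabilizer $\Ga$, and then transplant them to all other non-reductive groups.

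\subsection{The additive group}

\begin{lemma}\label{L:chart}
Let $\Gamma$ be a smooth group algebraic space over a complete noetherian local ring $O$ with algebraically closed residue field. If $B\Gamma$ has a quotient chart at its closed point, then there are an \'etale homomorphism $H\to\Gamma$ and a monomorphism $H\to\GL_{n,O}$.
\end{lemma}
\begin{proof}
By Hensel's lemma, the tautological $O$-point of $B\Gamma$ lifts to the chart. Let $H$ be the automorphism group of the lift. An \'etale morphism has \'etale diagonal, so $H\to\Gamma$ is \'etale. The chart is representable over $B\GL_n$, which gives the monomorphism.
\end{proof}

For an element $a$ of a ring, let $G_{(a)}$ be the group scheme $\{1+ax\ne0\}\subseteq\Aff^1$ with law $x+y+axy$. It is $\Ga$ where $a=0$. Where $a$ is invertible, the character $1+ax$ identifies it with $\Gm$. This group, which appears in \cite[Ex.~1.4]{AHR20}, is linear. We modify it in two ways.

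\begin{example}[A group scheme over a cusp]\label{E:cusp}
Consider $G_{(6t)}$ over $\ZZ[t]$. Modulo $t^3$, the truncated logarithm $x-3tx^2+12t^2x^3$ is an isomorphism $G_{(6t)}\to\Ga$. Let
\[
C=\ZZ[t^3,t^4,t^5]=\ZZ[t]\times_{\ZZ[t]/(t^3)}\ZZ.
\]
By patching of flat modules \cite[Thm.~2.2]{Fer}, the groups $G_{(6t)}$ and $\mathbb G_{a,\ZZ}$ glue to a flat affine group scheme $\Gamma$ over $C$. It is of finite type by the Artin--Tate lemma, and smooth because its fibers are. We claim that for every algebraically closed field $K$ of characteristic zero, the stack $B\Gamma$ over $O=K+t^3K[[t]]$ has no quotient chart at its closed point.

Otherwise, take $H$ as in Lemma~\ref{L:chart}. A generator of the free $O$-module $\Lie H=\Lie\Gamma$ acts by a matrix $\theta\in M_n(O)$. Over $K[[t]]$, this generator is $e\,\partial/\partial x$ for a unit $e$. Over an algebraic closure of $K((t))$, we have $H^0\cong\Gm$, and $H^0\to\Gamma\cong\Gm$ is the $m$th power map for some $m\ne0$. The weights $n_i$ of $H^0$ in the faithful representation are not all zero. The eigenvalues of $\theta$ are $6ten_i/m$, so
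\[
\tr(\theta^2)=36\,m^{-2}\Bigl(\sum_in_i^2\Bigr)e^2t^2.
\]
This has valuation $2$. No element of $O$ has valuation $2$, a contradiction.
\end{example}

\begin{example}[An Artin--Schreier modification]\label{E:AS}
Consider $G_{(t)}$ over $\FF_p[t]$. For an $\FF_p[t]$-scheme $T$, let $T_0$ be its fiber over $t=0$, and put
\[
\Gamma(T)=\{(g,y)\in G_{(t)}(T)\times\cO(T_0):\ y^p-y=g|_{T_0}\}.
\]
This group functor is the \'etale space over $G_{(t)}$ of a constructible sheaf, namely the direct image of the Artin--Schreier cover of the special fiber. So $\Gamma$ is a smooth group algebraic space of finite presentation, though not separated. Its fiber at $t=0$ is $\Ga$, with coordinate $y$, and its other fibers are $\Gm$. We claim that for every algebraically closed field $K$ of characteristic $p$, the stack $B\Gamma$ over $O=K[[t]]$ has no quotient chart at its closed point.

Otherwise, take $H$ as in Lemma~\ref{L:chart}. It is a smooth separated group scheme, and the kernel $N$ of $H\to G_{(t)}$ is \'etale and separated over $O$. The group $H_K^0$ is isogenous to $\Ga$, hence isomorphic to it. It therefore contains an element of order $p$ above $y=1$, and this element lies in $N(K)$.

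Lift it to $\gamma\in N(O)$. Then $\gamma^p=1$ as $N$ is \'etale, and $\gamma$ is generically non-trivial as $N$ is separated. Moreover, $\gamma$ lies in the open subgroup $H^0$. But the geometric generic fiber of $H^0$ is $\Gm$, which has no point of order $p$.
\end{example}

\subsection{Arbitrary non-reductive groups}

\begin{proof}[Proof of Theorem~\ref{T:converse}]
Condition (1) implies (2) and (3) by Theorem~\ref{T:main} with trivial $\lambda$.

Suppose that the geometric stabilizer $G$ of $\cG$ is not geometrically reductive. Then the unipotent radical $U$ of $G_\red$ contains a central subgroup $\Ga$. The quotient $G_\red/\Ga$ is a torsor under $U/\Ga$ over the affine group $G_\red/U$, so it is affine. Hence its thickening $G/\Ga$ is affine. We thus obtain a finite extension $k'/k$ and an \emph{affine} morphism
\[
\cY_0:=B\mathbb G_{a,k'}\to\cG.
\]

We next embed $\cY_0$ as a closed substack in a stack $\cY$ with no quotient chart at the point of $\cY_0$.

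To refute (3), choose a finite flat local $D$-algebra $D'$ with residue field $k'$. Let $\cY=B\Gamma\otimes_\ZZ D'$, with $\Gamma$ as in Example~\ref{E:cusp}. It has affine diagonal. The image of a quotient chart at the point of $\cY_0$ would be open, so it would contain a point of characteristic zero on the cusp $t=0$. This is excluded by Example~\ref{E:cusp}.

To refute (2), use the same stack in characteristic zero. In characteristic $p$, let $\cY=B\Gamma\otimes_{\FF_p}k'$, with $\Gamma$ as in Example~\ref{E:AS}.

In either case, let $\cX'$ be the pushout of $\cY\hookleftarrow\cY_0\to\cG$. By \cite[Thm.~1.8]{AHHR}, it exists as a quasi-separated algebraic stack and is a geometric pushout. This means that $\cG\to\cX'$ is a closed immersion, that $f\colon\cY\to\cX'$ is affine, and that $\cO_{\cX'}$ is the fiber product of the direct images of $\cO_\cY$ and $\cO_\cG$ over that of $\cO_{\cY_0}$. In particular, the ideal $\cI$ of $\cG$ is an $f_*\cO_\cY$-module, and $f$ is an isomorphism away from $\cG$. So $\cX'$ is quasi-compact with affine stabilizers.

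If $\cY$ has affine diagonal, then so does $\cX'$. To see this, let $T\to\cX'$ be a smooth presentation with $T$ affine, and put $Z=T\times_{\cX'}T$. The pullbacks $Z_\cY$ and $Z_\cG$ are affine. For a quasi-coherent sheaf $F$ on $Z$, consider the map $\cI\otimes F\to F$. Its source is a direct image from $Z_\cY$. Its kernel and cokernel are killed by $\cI$, so they are direct images from $Z_\cG$. Hence $F$ has no higher cohomology, and $Z$ is affine by Serre's criterion.

By \cite[Cor.~C]{Ryd23}, we can write $\cX'=\varprojlim\cX_\alpha$ with affine transition maps, where the $\cX_\alpha$ are of finite presentation over $D$ (resp.\ $k$). For large $\alpha$, the stack $\cX_\alpha$ has affine stabilizers \cite[Thm.~2.8]{HR15}, and has affine diagonal if $\cX'$ does \cite[Thm.~C]{Ryd15}. The morphism $\cG\to\cX_\alpha$ is affine and of finite type, and becomes a closed immersion in the limit. It is therefore a closed immersion for large $\alpha$.

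Thus $\cG$ is the residual gerbe of a closed point $x$ of $\cX_\alpha$. A quotient chart at $x$ would pull back, along the affine morphism $\cY\to\cX_\alpha$, to a quotient chart at the point of $\cY_0$. So there is none.
\end{proof}

\begin{remark}[Each condition is needed]\label{R:each}
Let $K$ be algebraically closed of characteristic zero. No two of (G1)--(G3) guarantee a quotient chart, even for stacks of finite type over $K$ with affine diagonal.

In Example~\ref{E:cusp}, the trivial cocharacter satisfies (G1) and (G3). Theorem~\ref{T:converse}, applied to a Borel subgroup of $\mathrm{SL}_2$, gives an example satisfying (G1) and (G2).

For the last pair, consider the group $\Aff^2\times\Gm$ over $K[\epsilon]$ with law
\[
(x,y,z)(x',y',z')=\bigl(x+x',\,y+y',\,zz'(1+\epsilon xy')\bigr).
\]
Let $\Gamma$ be its semidirect product with $\Gm$, acting by $(ux,u^{-1}y,z)$. This last copy of $\Gm$ satisfies (G2) and (G3) at the point of $B\Gamma$. The Lie algebra of $\Gamma$ has a relation $[X,Y]=\epsilon Z$, where $Z$ generates the Lie algebra of the central torus.

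Suppose that $H$ is as in Lemma~\ref{L:chart}. Modulo $\epsilon$, the element $Z$ is tangent to a torus of $H$ that acts faithfully, so it has an eigenvalue $c\ne0$. The generalized eigenspace of $c$ is a free $K[\epsilon]$-module of some rank $r>0$, stable under $X$ and $Y$. On it we get $0=\tr[X,Y]=\epsilon cr$, a contradiction.
\end{remark}

\begin{thebibliography}{AHHR24}
\bibitem[ABW82]{ABW} K.~Akin, D.~Buchsbaum and J.~Weyman, \emph{Schur functors and Schur complexes}, Adv. Math. \textbf{44} (1982).
\bibitem[Alp14]{Alp} J.~Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. \textbf{1} (2014).
\bibitem[AH26]{AH} J.~Alper and D.~Halpern-Leistner, \emph{The intrinsic approach to moduli theory}, arXiv:2603.21412.
\bibitem[AHHR24]{AHHR} J.~Alper, J.~Hall, D.~Halpern-Leistner and D.~Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma \textbf{12} (2024); arXiv:2205.08623.
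\bibitem[AHL23]{AHL} J.~Alper, J.~Hall and D.~B.~Lim, \emph{Coherently complete algebraic stacks in positive characteristic}, arXiv:2309.01388.
\bibitem[AHR20]{AHR20} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020).
\bibitem[AHR26]{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{The \'etale local structure of algebraic stacks}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{59} (2026); arXiv:1912.06162.
\bibitem[BDHK18]{BDHK} G.~B\'erczi, B.~Doran, T.~Hawes and F.~Kirwan, \emph{Geometric invariant theory for graded unipotent groups and applications}, J. Topol. \textbf{11} (2018).
\bibitem[CJ02]{CJ} B.~Conrad and A.~J.~de Jong, \emph{Approximation of versal deformations}, J. Algebra \textbf{255} (2002).
\bibitem[Fer03]{Fer} D.~Ferrand, \emph{Conducteur, descente et pincement}, Bull. Soc. Math. France \textbf{131} (2003).
\bibitem[FK10]{FK} V.~Franjou and W.~van der Kallen, \emph{Power reductivity over an arbitrary base}, Doc. Math., Extra Vol. Suslin (2010).
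\bibitem[Gro92]{Gro} F.~Grosshans, \emph{Contractions of the actions of reductive algebraic groups in arbitrary characteristic}, Invent. Math. \textbf{107} (1992).
\bibitem[HR15]{HR15} J.~Hall and D.~Rydh, \emph{Algebraic groups and compact generation of their derived categories of representations}, Indiana Univ. Math. J. \textbf{64} (2015).
\bibitem[HR19]{HR19} J.~Hall and D.~Rydh, \emph{Coherent Tannaka duality and algebraicity of Hom-stacks}, Algebra Number Theory \textbf{13} (2019).
\bibitem[HL14]{HL} D.~Halpern-Leistner, \emph{On the structure of instability in moduli theory}, arXiv:1411.0627.
\bibitem[Jan03]{Jan} J.~C.~Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[KS21]{KS} K.~Kurano and K.~Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. \textbf{61} (2021).
\bibitem[Ols06]{Ols} M.~Olsson, \emph{Deformation theory of representable morphisms of algebraic stacks}, Math. Z. \textbf{253} (2006).
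\bibitem[Ryd15]{Ryd15} D.~Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra \textbf{422} (2015).
\bibitem[Ryd23]{Ryd23} D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.
\bibitem[Ser68]{Ser} J.-P.~Serre, \emph{Groupes de Grothendieck des sch\'emas en groupes r\'eductifs d\'eploy\'es}, Publ. Math. IH\'ES \textbf{34} (1968).
\bibitem[SK09]{SK} V.~Srinivas and W.~van der Kallen, \emph{Finite Schur filtration dimension for modules over an algebra with Schur filtration}, Transform. Groups \textbf{14} (2009).
\bibitem[TK10]{TK} A.~Touz\'e and W.~van der Kallen, \emph{Bifunctor cohomology and cohomological finite generation for reductive groups}, Duke Math. J. \textbf{151} (2010).
\end{thebibliography}

\end{document}
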